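\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}

\newtheorem{ThmIntro}{Theorem}
\newtheorem{CorIntro}[ThmIntro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\eps}{\varepsilon}

\title{Amenable groups with Shalom's Property $H_T$ and without the Liouville property.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit finitely presented metabelian groups on which simple
random walks have positive speed, and whose first reduced cohomology
vanishes in every isometric $L^p$-representation without invariant
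vectors, $1<p<\infty$. In particular, an amenable group with Shalom's
Property $H_{FD}$ need not be Liouville. We also determine which of
the Baumslag groups
$\F_2[X_i^{\pm1},(1+X_i)^{-1}:1\leq i\leq k]\rtimes\Z^{2k}$
have Property $H_{FD}$: they are those with $k\leq4$. The threshold
is given by the dimension of the Sierpi\'nski gasket.
\end{abstract}

\section{Introduction}

\subsection{Property $H_{FD}$ and sublinear cocycles.}

A group has Property $H_{FD}$ if each of its unitary representations
with non-zero first reduced cohomology contains a non-zero
finite-dimensional subrepresentation. It has the stronger Property
$H_T$ if each such representation has a non-zero invariant vector.
These notions are due to Shalom \cite{Sh}. He showed that $H_{FD}$ is
a quasi-isometry invariant of finitely generated amenable groups, and
that an infinite group of this kind with $H_{FD}$ virtually maps onto
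$\Z$. Building on work of Delorme \cite{Del}, he established $H_{FD}$
for polycyclic groups. He also proved it for the lamplighter group
$(\Z/2)\wr\Z$. Solvable groups of finite Pr\"ufer rank were treated
by Cornulier and Tessera \cite{CT}. On the other hand, $\Z\wr\Z$ and
$(\Z/2)\wr\Z^3$ do not have $H_{FD}$; see \cite{Sh,EO}.

Tessera \cite{Te} gave a two-step method for proving that reduced
cohomology vanishes. The first step shows that cocycles of a mixing
$L^p$-representation grow sublinearly, because the terms of the
cocycle relation are almost disjoint. The second step, which goes
back to \cite{CTV}, averages the cocycle over F\o lner sets of defect
$O(1/r)$ lying in the ball of radius $r$. This produces almost fixed
points. Thom \cite{Th} has recently extended the method to uniformly
convex spaces.

\subsection{The Liouville property.}

A random walk is Liouville if its bounded harmonic functions are
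constant. For a simple random walk on a group, this amounts to zero
asymptotic entropy, and to zero speed \cite{KV,Der}.

The known probabilistic criteria for $H_{FD}$ all ask that the walk
be slow. Ozawa \cite{Oz} deduced $H_{FD}$ from slow growth of the
entropy. Erschler and Ozawa \cite{EO} deduced it from a lower bound
on the probability of lying within distance $c\sqrt n$ of the origin
at time $n$. In the other direction, Brieussel and Zheng \cite{BZ}
found amenable groups with $H_T$ whose speed function is arbitrarily
close to linear. Their groups are still Liouville, and so is, to our
knowledge, every amenable group for which $H_{FD}$ has been
established. These works leave the following question open (see
\cite{Zh} for a survey of the subject).

\begin{ques}
Is every finitely generated amenable group with Property $H_{FD}$
Liouville?
\end{ques}

We show that the answer is no, even for finitely presented metabelian
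groups with Property $H_T$.

The proof follows the two steps of \cite{Te}, with two changes.
First, the averaging step does not need the F\o lner set of defect
$1/r$ to lie in a ball of radius $r$. It only needs the cocycle to be
$o(r)$ on this set. Our F\o lner sets have more than $2^{r^3}$
elements, so their diameter is at least of order $r^3$. Second, the
representation is not assumed to be mixing. Sublinearity comes
instead from an arithmetic property of the group: every non-trivial
character of its abelian normal subgroup has a thick support.

\section{Main results}

{\it (Reduced cohomology is defined in Section~\ref{prelim}.)}

\begin{defn}
Let $k\geq1$, let $q\geq2$ be a power of $2$, and let $\F$ be the
field with $q$ elements. Consider the ring
$$A=\F\bigl[X_i,\,(X_i-a)^{-1}\;:\;1\leq i\leq k,\ a\in\F\bigr].$$
Put $d=kq$, index the coordinates of $\Z^d$ by the pairs $(i,a)$, and
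let $z\in\Z^d$ act on $A$ as multiplication by the unit
$$u^z=\prod_{i,a}(X_i-a)^{z_{i,a}}.$$
We define
$$B(k,q)=A\rtimes\Z^d,\qquad \kappa(k,q)=k\log_2\frac{2q}{2q-1}.$$
\end{defn}

The groups $B(k,2)$ are the characteristic $2$, several-variable
versions of Baumslag's group \cite{Ba}.

\begin{ThmIntro}\label{main}
Let $1<p<\infty$ and assume that $\kappa(k,q)<\min(p,2)$. Then
$\overline{H^1}(B(k,q),\pi)=0$ for every isometric representation
$\pi$ on an $L^p$-space with no non-zero invariant vector.
\end{ThmIntro}

Erschler \cite{Er} discovered that Baumslag groups in at least three
variables are not Liouville; Erschler and Frisch \cite{EF} have since
proved much more general results. We include a short proof for
$B(k,q)$, $k\geq3$. Since $\kappa(k,q)<1$ when $q\geq k$, we obtain
the answer to the question above.

\begin{CorIntro}\label{answer}
Let $q\geq k\geq3$. The metabelian group $G=B(k,q)$ has the following
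properties.
\begin{itemize}
\item It is finitely presented.
\item For every finitely supported symmetric probability measure
whose support generates $G$, the random walk has positive speed and
is not Liouville.
\item For every $1<p<\infty$ and every isometric representation $\pi$
on an $L^p$-space with no non-zero invariant vector,
$\overline{H^1}(G,\pi)=0$. In particular, $G$ has Property $H_T$.
\end{itemize}
\end{CorIntro}

When $q=2$, the number $\kappa(k,2)=k(2-\log_23)$ is the codimension
of a product of $k$ Sierpi\'nski gaskets in $\R^{2k}$. It is the true
critical exponent.

\begin{ThmIntro}\label{sharp}
If $1<p<\kappa(k,2)$, then $B(k,2)$ has an isometric representation
$\pi$ on an $L^p$-space, with no non-zero finite-dimensional
subrepresentation, such that $\overline{H^1}(B(k,2),\pi)\neq0$.
\end{ThmIntro}

The inequality $\kappa(k,2)<2$ means that $(4/3)^k<4$. As
$(4/3)^4<4<(4/3)^5$, Theorems~\ref{main} and~\ref{sharp} with $p=2$
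give a dichotomy.

\begin{CorIntro}
The group $B(k,2)$ has Property $H_T$ if $k\leq4$, and does not have
Property $H_{FD}$ if $k\geq5$.
\end{CorIntro}

Thus $B(3,2)$ and $B(4,2)$ also answer the question. For these two
groups, the conclusion of Theorem~\ref{main} holds for $p>\kappa$ and
fails for $1<p<\kappa$, where $\kappa\approx1.245$ and
$\kappa\approx1.660$ respectively. We do not treat the case
$p=\kappa$, and we do not claim that $\kappa(k,q)$ is optimal for
$q>2$.

\medskip

\noindent{\bf Invariance under quasi-isometry.} The results of Shalom
recalled above \cite[Theorems~4.3.1 and~4.3.3]{Sh} now apply.

\begin{CorIntro}
If $\kappa(k,q)<2$, then every finitely generated group
quasi-isometric to $B(k,q)$ has Property $H_{FD}$, and has a finite
index subgroup mapping onto $\Z$.
\end{CorIntro}

\section{Organization of the paper.}

Section~\ref{prelim} fixes the notation. In Section~\ref{supports} we
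prove that the support of a non-trivial character of $A$ has
codimension at most $\kappa$ in $\Z^d$, at every scale. In
Section~\ref{sublinear} we deduce that a cocycle is $o(r)$ on the
$r$-th standard F\o lner set, and Theorem~\ref{main} follows by
averaging in Section~\ref{proofmain}. Section~\ref{liouville}
completes the proof of Corollary~\ref{answer}. Theorem~\ref{sharp} is
proved in Section~\ref{nonvanishing}, which depends only on
Section~\ref{prelim}.

\section{Preliminaries}\label{prelim}

\subsection{First cohomology with values in a representation}

Let $\pi$ be a linear isometric representation of a finitely
generated group $G$ on a Banach space $E$. A cocycle is a map
$b:G\to E$ with $b(gh)=b(g)+\pi(g)b(h)$. The coboundaries are the
cocycles $g\mapsto v-\pi(g)v$. The space $\overline{H^1}(G,\pi)$ is
the quotient of the space of cocycles by the pointwise closure of the
coboundaries. A cocycle $b$ is zero in this quotient exactly when the
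affine action $\sigma(g)v=\pi(g)v+b(g)$ has almost fixed points, that
is, vectors $v_n$ with $\|\sigma(s)v_n-v_n\|\to0$ for each $s$ in a
finite generating set.

The function $\|b(\cdot)\|$ is symmetric and subadditive. The cocycle
relation also gives
\begin{align}
b(ghg^{-1})&=(1-\pi(ghg^{-1}))b(g)+\pi(g)b(h),\label{conj}\\
(1-\pi(g))b(h)&=(1-\pi(h))b(g)\qquad\text{if }gh=hg.\label{comm}
\end{align}
If $H$ is a finite subgroup and $v$ is the average of $b$ over $H$,
then
\begin{equation}\label{finite}
b(h)=v-\pi(h)v\qquad\text{for all }h\in H.
\end{equation}

\subsection{The geometry of $L^p$}

Scalars may be real or complex, and $1<p<\infty$. We put
$$\bar p=\min(p,2),\qquad K=\max(1,p-1).$$
An $L^p$-space is uniformly convex, hence reflexive, and satisfies
\begin{equation}\label{smooth}
\|y+x\|^{\bar p}+\|y-x\|^{\bar p}\leq2\|y\|^{\bar p}+2K\|x\|^{\bar p}.
\end{equation}
This is Clarkson's inequality for $p\leq2$; see \cite{BCL} for
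$p\geq2$.

\subsection{The groups $B(k,q)$}

From now on, $G=B(k,q)$ and $\kappa=\kappa(k,q)$. We write $A$
additively, and we denote by $\tau^z$ the element of $G$
corresponding to $z\in\Z^d$. Thus $\tau^zf\tau^{-z}=u^zf$ for
$f\in A$. Let $\tau_1,\dots,\tau_d$ correspond to the standard basis.
The monomials $u^z$ span $A$ over $\F$, so $G$ is generated by
$\F\subset A$ and the $\tau_l$.

Let $|z|$ be the sup norm on $\Z^d$, and put
$$A_r=\operatorname{span}_{\F}\{u^z:|z|\leq r\},\qquad
F_r=\{\tau^zf:|z|\leq r,\ f\in A_r\}.$$
For $a\in\F$ we have $a\,\tau^zf=\tau^z(u^{-z}a+f)$. Therefore
\begin{equation}\label{folner}
aF_r=F_r\quad(a\in\F),\qquad
\frac{|\tau_lF_r\vartriangle F_r|}{|F_r|}=\frac{2}{2r+1},\qquad
\tau_lF_r\subset F_{r+1}.
\end{equation}

\section{Supports of characters}\label{supports}

A character of $A$ is a homomorphism $\omega:(A,+)\to\{\pm1\}$. Its
{\it support} is
$$\supp(\omega)=\{z\in\Z^d:\ \omega\text{ is non-trivial on }\F u^z\}.$$
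Let $r$ be a power of $2$. The map $f\mapsto f^r$ is additive and
sends $\F u^w$ onto $\F u^{rw}$. Hence, for each $z\in\Z^d$,
\begin{equation}\label{decim}
f\mapsto\omega(u^zf^r)\ \text{ is a character with support }\
\{w:z+rw\in\supp(\omega)\}.
\end{equation}
This self-similarity is familiar from Ledrappier's example \cite{Le},
which is the case $k=1$, $q=2$.

\begin{thm}\label{thick}
There is an integer $c_0$ with the following property. If
$0\in\supp(\omega)$ and $L$ is a power of $2$, then $\supp(\omega)$
contains at least $L^{d-\kappa}$ points $z$ with $|z|\leq c_0L$.
\end{thm}

We begin with one variable. Let $R=\F[X,(X-a)^{-1}:a\in\F]$, with
monomials $u^z$, $z\in\Z^{\F}$.

\begin{lem}\label{onevar}
Let $Z\subset\{0,1\}^{\F}$ have more than $2^q/(2q)$ elements. Then
there are $h_z\in R$ such that $1=\sum_{z\in Z}u^zh_z^2$.
\end{lem}

\begin{proof}
The derivative of every element of $R$ is a square in $R$. Indeed,
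such an element is a polynomial $P$ divided by the square of a unit,
$P'$ is a polynomial in $X^2$, and $\F$ is perfect. Write
$(u^z)'=g_z^2$ and $(u^zu^w)'=D_{z,w}^2$. Then
\begin{equation}\label{wronski}
D_{z,w}^2=u^zg_w^2+u^wg_z^2=u^zu^w(\ell_z+\ell_w),
\qquad\text{where }\ \ell_z=\sum_{a\in\F}\frac{z_a}{X-a}.
\end{equation}

We claim that the $D_{z,w}$, for $z,w\in Z$, generate the unit ideal
of $R$. If not, they have a common zero
$\alpha\in\overline{\F}\smallsetminus\F$. By (\ref{wronski}), the
$\F_2$-linear map
$$\F_2^{\F}\to\overline{\F},\qquad z\mapsto\ell_z(\alpha),$$
is constant on $Z$. Its image contains the $q$ distinct non-zero
elements $1/(\alpha-a)$, so it has at least $2q$ elements, since its
cardinality is a power of $2$. Each fibre therefore has at most
$2^q/(2q)$ elements, which contradicts the assumption on $Z$.

So $1=\sum e_{z,w}D_{z,w}$ for some $e_{z,w}\in R$. Squaring gives
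$1=\sum e_{z,w}^2(u^zg_w^2+u^wg_z^2)$. As a sum of squares is a
square, this has the required form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thick}]
There are finitely many sets $Z$ as in the lemma. So there is $c_0$
such that, for each of them, $1$ is an $\F$-linear combination of
monomials $u^y\in R$ with $|y|\leq c_0$ and $y$ congruent modulo $2$
to an element of $Z$.

Consider a character of $R$ whose support contains $0$. By the
previous paragraph, for each such $Z$ its support contains a point
$y$ with $|y|\leq c_0$ that is congruent to an element of $Z$. Hence
the points of its support of norm at most $c_0$ miss at most
$2^q/(2q)$ classes modulo $2$. They meet at least
$2^q(1-\frac1{2q})$ classes.

Now let $\omega$ be a character of $A$ with $0\in\supp(\omega)$. We
apply this to the variables $X_1,\dots,X_k$ in turn. At step $i$ we
use the characters $f\mapsto\omega(u^zf(X_i))$ of $R$, where $z$ runs
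over the points found at the previous step. We obtain at least
$$\Bigl(2^q\bigl(1-\tfrac1{2q}\bigr)\Bigr)^k=2^{d-\kappa}$$
points of $\supp(\omega)$ of norm at most $c_0$, pairwise distinct
modulo $2$.

Finally, we show by induction on $j\geq0$ that $\supp(\omega)$
contains at least $2^{j(d-\kappa)}$ points of norm at most
$c_0(2^j-1)$, pairwise distinct modulo $2^j$. For $j=0$ take the
origin. Given such a point $z$ at stage $j$, apply the previous
paragraph to the character (\ref{decim}) with $r=2^j$. This yields at
least $2^{d-\kappa}$ points $z+2^jw\in\supp(\omega)$ with
$|w|\leq c_0$. As $z$ and $w$ vary, all these points are distinct
modulo $2^{j+1}$.
\end{proof}

We shall use the theorem in the following two-scale form. Put
$c_1=c_0+1$.

\begin{cor}\label{twoscale}
Let $r$ and $L$ be powers of $2$, and let
$W=\{w\in\Z^d:|w|\leq c_1L\}$. The subgroups $H_w=u^{rw}A_r$,
$w\in W$, generate a subgroup containing $A_{Lr}$. A character of $A$
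that is non-trivial on $A_{Lr}$ is non-trivial on at least $\eta|W|$
of the $H_w$, where
$$\eta=(3c_1)^{-d}L^{-\kappa}.$$
\end{cor}

\begin{proof}
Every $z$ with $|z|\leq Lr$ can be written $z=z_0+rw_0$ with
$|z_0|\leq r$ and $|w_0|\leq L$. This proves the first assertion.

Suppose that such a point $z$ lies in $\supp(\omega)$. By
Theorem~\ref{thick} and (\ref{decim}), there are at least
$L^{d-\kappa}$ points $w$ with $|w|\leq c_0L$ and
$z+rw\in\supp(\omega)$. For each of them, $\omega$ is non-trivial on
$\F u^{z+rw}\subset H_{w_0+w}$, and $w_0+w\in W$. It remains to note
that $|W|\leq(3c_1L)^d$.
\end{proof}

\section{Sublinearity of cocycles}\label{sublinear}

Throughout this section, $\pi$ is an isometric representation of $G$
on an $L^p$-space $E$, and $b$ is a cocycle. For $f\in A$ we have
$\pi(f)^2=1$. So the operators $(1\pm\pi(f))/2$, $f\in A$, are
commuting projections of norm at most $1$.

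\begin{thm}\label{sublinthm}
Assume that $\kappa<\bar p$ and that $\pi$ has no non-zero invariant
vector. Then
$$\max_{g\in F_r}\|b(g)\|=o(r)\qquad(r\to\infty).$$
\end{thm}

We deal first with $\Z^d$, and then with $A$.

\begin{lem}\label{drift}
If $\pi$ has no non-zero invariant vector, then
$\|b(\tau^z)\|=o(|z|)$.
\end{lem}

\begin{proof}
By subadditivity, it suffices to show that $\|b(\tau^n)\|=o(n)$ for
$\tau=\tau_l$. By the mean ergodic theorem,
$$\frac{b(\tau^n)}n=\frac1n\sum_{m=0}^{n-1}\pi(\tau^m)b(\tau)$$
converges in norm to some vector $\beta$. By (\ref{comm}), the
sequence $(1-\pi(\tau^z))b(\tau^n)$ is bounded for each $z$, so
$\beta$ is $\Z^d$-invariant. We show that $\beta$ is also
$A$-invariant, which forces $\beta=0$.

Fix $f\in A$, and put $f_n=\tau^nf\tau^{-n}$ and
$P_n=(1+\pi(f_n))/2$. Since $f$ and $f_n$ commute, (\ref{conj}) and
(\ref{comm}) give
$$\|(1-\pi(f))(1-\pi(f_n))b(\tau^n)\|\leq4\|b(f)\|.$$
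Dividing by $n$, we see that $\eps_n=\|(1-P_0)(1-P_n)\beta\|$ tends
to $0$. As $\pi(\tau)\beta=\beta$, we also have
$\|(1-P_m)(1-P_{m+n})\beta\|=\eps_n$ for all $m$, and
$\gamma=\|(1-P_m)\beta\|$ does not depend on $m$.

Suppose that $\gamma>0$. For positive integers $J$ and $N$, set
$$y_0=\beta,\qquad y_i=P_{iN}\,y_{i-1},\qquad x_i=y_{i-1}-y_i
\qquad(1\leq i\leq J).$$
Then $x_i=P_NP_{2N}\cdots P_{(i-1)N}(1-P_{iN})\beta$, so
$$\|x_i\|\geq\gamma-\sum_{l=1}^{i-1}\eps_{lN}.$$
Given $J$, choose $N$ so that $\|x_i\|\geq\gamma/2$ for all
$i\leq J$. The vector $y_i$ is the midpoint of $y_{i-1}$ and
$\pi(f_{iN})y_{i-1}$. These two vectors have the same norm, which is
at most $\|\beta\|$, and their distance is $2\|x_i\|\geq\gamma$. By
uniform convexity, $\|y_i\|\leq(1-\delta)\|y_{i-1}\|$, where
$\delta>0$ depends only on $p$ and $\gamma/\|\beta\|$. Thus
$$\gamma/2\leq\|x_J\|\leq\|y_{J-1}\|\leq(1-\delta)^{J-1}\|\beta\|,$$
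which is absurd for large $J$. Hence $\gamma=0$, that is,
$\pi(f)\beta=\beta$.
\end{proof}

The next lemma takes the place of the disjointness lemma of
\cite{Te}. It is the classical Enflo type inequality for $L^p$,
applied to a cube of commuting involutions; compare \cite{NP}.

\begin{lem}\label{type}
For all $h_1,\dots,h_n\in A$,
$$\|b(h_1+\dots+h_n)\|^{\bar p}\leq K\sum_{i=1}^n\|b(h_i)\|^{\bar p}.$$
\end{lem}

\begin{proof}
Let $v$ satisfy (\ref{finite}) for the finite group generated by the
$h_i$. Put $P_i=(1+\pi(h_i))/2$ and
$$x_i=P_1\cdots P_{i-1}(1-P_i)v,\qquad y_i=x_i+\dots+x_n,\qquad
y_{n+1}=0.$$
Then $\|x_i\|\leq\|b(h_i)\|/2$. The isometry $\pi(h_i)$ fixes
$y_{i+1}$ and sends $x_i$ to $-x_i$, so
$\|y_i\|=\|y_{i+1}+x_i\|=\|y_{i+1}-x_i\|$. By (\ref{smooth}),
$$\|y_i\|^{\bar p}\leq\|y_{i+1}\|^{\bar p}+K\|x_i\|^{\bar p}.$$
Hence $\|y_1\|^{\bar p}\leq2^{-\bar p}K\sum_i\|b(h_i)\|^{\bar p}$.
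The vector $v-y_1=P_1\cdots P_nv$ is fixed by every $\pi(h_i)$.
Therefore $b(h)=(1-\pi(h))y_1$ for $h=h_1+\dots+h_n$, and
$\|b(h)\|\leq2\|y_1\|$.
\end{proof}

\begin{lem}\label{poincare}
There is a constant $C=C(p,k,q)$ such that, with the notation of
Corollary~\ref{twoscale},
$$\max_{f\in A_{Lr}}\|b(f)\|\leq
C\,L^{\kappa/\bar p}\,\max_{w\in W}\max_{h\in H_w}\|b(h)\|.$$
\end{lem}

\begin{proof}
Let $H\supset A_{Lr}$ be the finite group generated by the $H_w$. Let
$\lambda$ be the uniform probability measure on $A_{Lr}$. Let $m$ be
the average, over $w\in W$, of the uniform probability measures on
the $H_w$. For $n\geq1$, consider the function
$$\phi=(\delta_0-\lambda)*m^{*n}$$
on $H$.

Every character $\omega$ of $H$ extends to $A$. If $\omega$ is
trivial on $A_{Lr}$, then $\hat\phi(\omega)=0$. Otherwise
$\hat\lambda(\omega)=0$, and $\hat m(\omega)$, being the proportion
of the $w$ for which $\omega$ is trivial on $H_w$, lies in
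$[0,1-\eta]$. So convolution by $\phi$ has norm at most $(1-\eta)^n$
on $\ell^2(H)$. Its norm on $\ell^1(H)$ and on $\ell^\infty(H)$ is at
most $2$. By the Riesz--Thorin theorem, its norm on $\ell^p(H)$ is at
most $2(1-\eta)^{\theta n}$, where $\theta=2\min(1/p,1-1/p)$. We take
$$n=\lceil2/(\theta\eta)\rceil,$$
so that this norm is at most $1/2$.

The same bound holds for $\pi(\phi)=\sum_h\phi(h)\pi(h)$, by the
usual transference argument. Indeed, the map
$v\mapsto(\pi(h)v)_{h\in H}$ from $E$ to $\ell^p(H;E)$ is a multiple
of an isometry, and it intertwines $\pi(\phi)$ with convolution by
$\phi$. By Fubini's theorem, this convolution has the same norm on
$\ell^p(H;E)$ as on $\ell^p(H)$.

Let $v$ satisfy (\ref{finite}) for $H$, and put
$y=(1-\pi(\lambda))v$. As $\pi(\lambda)$ is a projection commuting
with $\pi(m)$,
$$y=\pi(\phi)y+(1-\pi(\lambda))(1-\pi(m)^n)v.$$
It follows that $\|y\|\leq4\|(1-\pi(m)^n)v\|$. Now $(1-\pi(m)^n)v$ is
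the expectation of $b(h_1+\dots+h_n)$, where the $h_i$ are
independent with law $m$. By Lemma~\ref{type},
$$\|y\|\leq4(Kn)^{1/\bar p}\max_{w\in W}\max_{h\in H_w}\|b(h)\|.$$
For $f\in A_{Lr}$ we have $b(f)=(1-\pi(f))y$, so
$\|b(f)\|\leq2\|y\|$. Since $n\leq3(3c_1)^dL^\kappa/\theta$, the
lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sublinthm}]
Put
$$M(r)=\max_{f\in A_r}\|b(f)\|,\qquad
N(r)=\max_{|z|\leq r}\|b(\tau^z)\|.$$
By Lemma~\ref{drift}, $N(r)=o(r)$. An element of $H_w$ has the form
$\tau^{rw}f\tau^{-rw}$ with $f\in A_r$. So Lemma~\ref{poincare}
gives, for all powers $r$ and $L$ of $2$,
$$M(Lr)\leq C\,L^{\kappa/\bar p}\bigl(M(r)+2N(c_1Lr)\bigr).$$
Since $\kappa<\bar p$, we can fix $L\geq2$ with
$CL^{\kappa/\bar p}\leq L/2$. Then
$$\frac{M(Lr)}{Lr}\leq\frac12\,\frac{M(r)}r+\frac{N(c_1Lr)}r,$$
and the last term tends to $0$ as $r\to\infty$. Therefore
$M(L^i)/L^i\to0$. As $M$ is non-decreasing, $M(r)=o(r)$. Finally,
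$\|b(g)\|\leq N(r)+M(r)$ for $g\in F_r$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofmain}

We use the averaging argument of \cite{CTV,Te}. Let $b$ be a cocycle,
let $\sigma$ be the associated affine action, and put
$$v_r=\frac1{|F_r|}\sum_{g\in F_r}b(g).$$
Since $\sigma(s)b(g)=b(sg)$, the vector $\sigma(s)v_r$ is the average
of $b$ over $sF_r$. By (\ref{folner}), $v_r$ is fixed by $\sigma(a)$
for every $a\in\F$, and
$$\|\sigma(\tau_l)v_r-v_r\|\leq\frac2{2r+1}\,
\max_{g\in F_{r+1}}\|b(g)\|.$$
The right-hand side tends to $0$ by Theorem~\ref{sublinthm}. So
$\sigma$ has almost fixed points, and $b$ is zero in
$\overline{H^1}(G,\pi)$.\qed

\section{Finite presentation and the Liouville property}\label{liouville}

The two propositions of this section are not new in substance (see
\cite{Ba,BS} and \cite{Er,EF}). We prove them in the form we need.

\begin{prop}\label{fp}
The group $B(k,q)$ is finitely presented.
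\end{prop}

\begin{proof}
We use the theorem of Bieri and Strebel \cite{BS}. For a finitely
generated $\Z[\Z^d]$-module $A$, the group $A\rtimes\Z^d$ is finitely
presented if and only if, for every non-zero homomorphism
$\chi:\Z^d\to\R$, the module $A$ is finitely generated over the
monoid ring of $\{\chi\geq0\}$ or over that of $\{\chi\leq0\}$.

Given $\chi$, choose a basis vector $e_{i,a}$ with
$\chi(e_{i,a})\neq0$, and choose $a'\neq a$ in $\F$. The identity
$$(X_i-a)-(X_i-a')+(a-a')=0$$
is a relation, with non-zero coefficients, between the monomials of
exponents $e_{i,a}$, $e_{i,a'}$ and $0$. The values of $\chi$ at
these three exponents are not all equal. Replacing $\chi$ by $-\chi$
if necessary, we may assume that their minimum is attained only once.
Dividing by the corresponding monomial, we get
$1\in\F u^w+\F u^{w'}$ with $\chi(w),\chi(w')>0$. Multiplying by a
high power of this relation expresses any $u^z$ as an $\F$-linear
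combination of monomials $u^y$ with $\chi(y)\geq0$. So the finite set
$\F$ generates $A$ over the monoid ring of $\{\chi\geq0\}$.
\end{proof}

\begin{prop}\label{entropy}
Let $k\geq3$, and let $\mu$ be a finitely supported symmetric
probability measure whose support generates $B(k,q)$. Then the
$\mu$-random walk has positive speed and is not Liouville.
\end{prop}

\begin{proof}
It suffices to show that the entropy of $\mu^{*n}$ grows linearly.
The walk is then not Liouville by the entropy criterion
\cite{KV,Der}. It has positive speed because the entropy is at most a
constant times the mean distance from the origin, plus $O(\log n)$.

For $z\in\Z^d$, let $\bar z=(z_{i,0})_i\in\Z^k$. Monomials $u^z$ with
distinct $\bar z$ are linearly independent. Indeed, $u^z$ is
$X_1^{\bar z_1}\cdots X_k^{\bar z_k}$ times a power series with
non-zero constant term, and in a linear relation the term with
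lexicographically least $\bar z$ cannot cancel.

Let $e$ be the identity of $G$, and let $a\in G$ be the element $1$
of $A$. As $a=((X_1+1)-1)X_1^{-1}$, this element is a commutator. So
it is a word of even length in the support of $\mu$, and some power
$\mu'=\mu^{*2N}$ charges both $e$ and $a$. Write
$$\mu'=\eps\,\frac{\delta_e+\delta_a}2+(1-\eps)\mu'',$$
with $0<\eps<1$ and $\mu''$ a probability measure. We realize the
$\mu'$-walk $(W_n)$ as follows. Each time is marked independently
with probability $\eps$. At a marked time $i$ the step is
$a^{\xi_i}$, where $\xi_i$ is a fair bit. At other times the step has
law $\mu''$.

Let $Z_n$ be the projection of $W_n$ to $\Z^d$. Condition on the
marks and on the unmarked steps; this determines the sequence
$(Z_n)$. Then $W_n=f\tau^{Z_n}$, where $f$ is a fixed element of $A$
plus $\sum\xi_iu^{Z_{i-1}}$, the sum being over the marked times
$i\leq n$. So the conditional entropy of $W_n$ is at least $\log2$
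times the number of marked times $i\leq n$ such that
$\bar Z_{i-1}\notin\{\bar Z_0,\dots,\bar Z_{i-2}\}$.

The steps of the walk $(\bar Z_n)$ span $\R^k$, and $k\geq3$, so this
walk has a probability $\gamma>0$ of never returning to the origin.
By time reversal, $\bar Z_{i-1}$ is a new point with probability at
least $\gamma$. The mark at time $i$ is independent of this event.
Hence the entropy of $W_n$ is at least $n\eps\gamma\log2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{answer}]
If $q\geq k\geq3$, then
$(1-\frac1{2q})^k>1-\frac k{2q}\geq\frac12$, so $\kappa<1$. Apply
Propositions~\ref{fp} and~\ref{entropy} and Theorem~\ref{main}.
\end{proof}

\section{Non-vanishing of the first reduced cohomology below the
critical exponent.}\label{nonvanishing}

We now prove Theorem~\ref{sharp}. Here $q=2$, $d=2k$ and
$2^{-\kappa}=(3/4)^k$. The construction adapts the standard one for
$(\Z/2)\wr\Z^3$ (see \cite{Sh,EO}), with a single lamp replaced by a
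product of Sierpi\'nski gaskets.

\medskip

\noindent{\bf An infinite invariant measure.} Let $\Z_2$ be the ring
of $2$-adic integers. A point $\xi=(x_i,y_i)_{i\leq k}$ of
$\Z_2^{2k}$ is {\it admissible at rank $j$} if there is no $i$ for
which the $j$-th binary digits of $x_i$ and $y_i$ both equal $1$. At
each rank, $3^k$ of the $4^k$ possible digit vectors are admissible.

Let $Y_j$ be the set of points that have no coordinate in $\Z$ and
are admissible at all ranks $\geq j$. Put $Y=Y_0$ and
$\Omega=\bigcup_jY_j$. We define a measure $\nu$ on $Y_j$ as follows.
Each choice of the digits of rank $<j$ has mass $3^{-kj}$. The digit
vectors of rank $\geq j$ are independent and uniform among the
admissible ones. (The points with a coordinate in $\Z$ are null for
this law.) These definitions agree on $Y_j\subset Y_{j+1}$. They give
a $\sigma$-finite measure $\nu$ on $\Omega$, with $\nu(Y)=1$.

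Adding an integer to an element of $\Z_2\smallsetminus\Z$ changes
finitely many digits. So a translation by $z\in\Z^d$ preserves
$\Omega$, and acts on each piece of a countable partition by
replacing one initial block of digits by another of the same length.
It therefore preserves $\nu$. The translates of $Y$ cover $\Omega$.
Moreover, for all $\xi\in\Omega$ and $j\geq0$,
\begin{equation}\label{density}
2^{-jd}\,\#\{z\in[0,2^j)^d:\xi+z\in Y\}\leq(3/4)^{jk}=2^{-j\kappa},
\end{equation}
because $\xi+z$ runs once through each class modulo $2^j$.

\medskip

\noindent{\bf The representation and the cocycle.} For $x,y\in\Z_2$,
let $c(x,y)\in\F_2$ be $1$ if $x$ and $y$ never have the digit $1$ at
the same rank, and $0$ otherwise. For non-negative integers, Kummer's
theorem says that $c(x,y)=\binom{x+y}{x}\bmod2$. Hence
\begin{equation}\label{pascal}
c(x,y)=c(x-1,y)+c(x,y-1)
\end{equation}
for positive integers. This extends to all non-zero $x,y\in\Z_2$.
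Indeed, choose $j$ such that $x$ and $y$ are non-zero modulo $2^j$.
Then the digits of rank $\geq j$ contribute the same factor to the
three terms.

The ring $A$ is the quotient of
$\F_2[s_i^{\pm1},t_i^{\pm1}:i\leq k]$ by the relations
$1+s_i+t_i=0$, where $s_i=X_i$ and $t_i=1+X_i$. On $\Omega$ we have
$1_Y(\xi)=\prod_ic(x_i,y_i)$. By (\ref{pascal}), each $\xi\in\Omega$
thus defines a character $\omega_\xi$ of $A$ such that
$$\omega_\xi(u^z)=(-1)^{1_Y(\xi-z)}.$$
As $\omega_{\xi-z}(f)=\omega_\xi(u^zf)$, the formulas
$$\pi(f)\phi(\xi)=\omega_\xi(f)\phi(\xi),\qquad
\pi(\tau^z)\phi(\xi)=\phi(\xi-z)$$
define an action of $G$ on measurable functions, which is isometric
on $L^p(\Omega,\nu)$.

Let $\mathbf 1$ be the constant function, and put
$b(g)=\mathbf 1-\pi(g)\mathbf 1$. Write $a$ for the element $1$ of
$A$. Then $b(\tau_l)=0$ and $b(a)=2\cdot1_Y$. These elements generate
$G$, so $b$ is a cocycle with values in $L^p(\Omega,\nu)$.

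\medskip

\noindent{\bf A Hardy inequality.} Let $S_j$ be the average of the
operators $\pi(\tau^z)$ over $z\in[0,2^j)^d$. By Jensen's inequality,
the invariance of $\nu$ and (\ref{density}),
\begin{equation}\label{thin}
\|1_YS_j\phi\|_p\leq2^{-j\kappa/p}\|\phi\|_p.
\end{equation}
We have $S_{j+1}=S_jT_j$, where $T_j$ is the average of the
$\pi(\tau^{2^jw})$ over $w\in\{0,1\}^d$. Writing
$D(\phi)=\max_l\|\phi-\pi(\tau_l)\phi\|_p$, we also have
$\|\phi-T_j\phi\|_p\leq d\,2^jD(\phi)$. By (\ref{thin}),
$1_YS_j\phi\to0$ in $L^p$, so
$$1_Y\phi=\sum_{j\geq0}1_YS_j(\phi-T_j\phi).$$
Applying (\ref{thin}) to each term gives
\begin{equation}\label{hardy}
\|1_Y\phi\|_p\leq d\sum_{j\geq0}2^{j(1-\kappa/p)}\,D(\phi).
\end{equation}
The series converges because $p<\kappa$.

\begin{proof}[Proof of Theorem~\ref{sharp}]
Suppose that $b$ is the limit of the coboundaries
$g\mapsto\phi_n-\pi(g)\phi_n$, with $\phi_n\in L^p$. Evaluating at
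the $\tau_l$ gives $D(\phi_n)\to0$. Evaluating at $a$ gives
$1_Y\phi_n\to1_Y$ in $L^p$. Since $\nu(Y)=1$, this contradicts
(\ref{hardy}). Hence $\overline{H^1}(G,\pi)\neq0$.

Let $V\subset L^p$ be a finite-dimensional invariant subspace. The
essential supremum $h$ of the functions $|\phi|$, for $\phi$ in the
unit ball of $V$, belongs to $L^p$ and is $\Z^d$-invariant. By
(\ref{thin}), $1_Yh=1_YS_jh\to0$. So $h$ vanishes almost everywhere
on $Y$, hence on all its translates, and $V=0$.
\end{proof}

\end{document}
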